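\documentclass[a4paper,10pt]{book}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{{\rm d}}

\begin{document}
\title{On the failure of scattering for defocusing wave systems\\ arbitrarily close to the pure power}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\frontmatter
Does every finite-energy solution of the defocusing, energy sub-critical wave equation scatter? In $\R^3$ with $3<p<5$ this is open even for radial data. For radial data the answer is known to be yes once a repulsive Coulomb potential is added.

We show that, without the Coulomb term, the answer is no for systems whose potential energy is an arbitrarily small $C^K$ perturbation of $|u|^{p+1}/(p+1)$ and is still homogeneous and strictly convex. In every dimension $d\geq3$ and for every sub-critical power we construct a radial finite-energy solution all of whose energy falls behind the light cone, by a distance $t^\beta$. For every super-critical power the same construction gives finite time blow-up with a positive amount of energy concentrating at one point. The unperturbed equation is not settled here.

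\tableofcontents
\mainmatter

\chapter{Introduction}

We consider the defocusing wave system
\begin{equation}\label{nlw}
\partial_t^2u-\Delta u+\nabla F(u)=0,\qquad u:\R^d\times\R\to\R^m,\quad d\geq3,
\end{equation}
where $F$ is positive away from the origin and homogeneous of degree $p+1>2$. The model case is the pure power
\[
F_*(u)=\frac{|u|^{p+1}}{p+1},\qquad \nabla F_*(u)=|u|^{p-1}u .
\]
The conserved energy is
\[
E=\int_{\R^d}\Big(\frac12|\nabla_{x,t}u|^2+F(u)\Big)\dd x,
\]
and the energy critical power is $p_e=1+\frac4{d-2}$. A solution \emph{scatters} if $\|\nabla_{x,t}(u-v)(t)\|_{L^2}\to0$ as $t\to+\infty$ for some finite-energy solution $v$ of the free wave equation.

\section{Background}

\paragraph{Energy critical case} For $p=p_e$, finite-energy solutions of the scalar equation are global and scatter; see Grillakis \cite{Gr}, Shatah-Struwe \cite{SS} and Bahouri-G\'erard \cite{BG}. As Tao \cite{Tao} points out, the regularity theory extends to the systems \eqref{nlw}, at least for $d\leq7$.

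\paragraph{Energy sub-critical case} For $p<p_e$, finite-energy solutions are global. For powers close to $1$, long range effects obstruct scattering (Glassey \cite{Gl}). For $1+\frac4{d-1}<p<p_e$, scattering is known under additional hypotheses, such as decay of the data (Strauss \cite{St}, Ginibre-Velo \cite{GV}, Yang \cite{Ya}) or a bound on the critical Sobolev norm (Dodson-Lawrie-Mendelson-Murphy \cite{DLMM}).

With finite energy alone, Shen proved scattering outside every light cone for $3\leq d\leq5$ and $1+\frac6d<p<p_e$ \cite{Sh2}. For radial solutions with $d=3$ and $3\leq p<5$ he also identified the only way in which scattering can fail \cite{Sh1}. Part of the energy, called the \emph{retarded energy}, must lie more than $t^\beta$ behind the light cone for every $\beta<\frac{2(p-2)}{p+1}$. He excluded this when the energy with weight $|x|^\kappa$, $\kappa>\frac{5-p}{p+1}$, is finite. We know of no earlier example of retarded energy with $p>1+\frac4{d-1}$, for a scalar equation or for a system.

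\paragraph{Coulomb potential} Li, Luo and Shen \cite{LLS} added the term $u/|x|$ to the scalar equation. They proved that all radial finite-energy solutions then scatter to linear Coulomb waves, for $3\leq d\leq5$ and $1+\frac4{d-1}<p\leq p_e$. They point out that the sub-critical problem without this term is open, even for radial data. That problem is our starting point.

\paragraph{Energy super-critical case} For $d=3$ and $p>5$, Tao \cite{Tao} constructed a defocusing potential on $\R^{40}$ with a discretely self-similar blow-up solution. For the pure power, blow-up is known for certain pairs $(d,p)$. See Shao-Wei-Zhang \cite{SWZ1} and Buckmaster-Chen \cite{BC} for complex solutions, and Cadiot-Ionescu-Palasek \cite{CIP} and Shao-Wei-Zhang \cite{SWZ2} for real ones.

\section{Goal of this paper}

Our goal is to show that retarded energy does occur, for potentials as close to $F_*$ as we wish. The order of the construction is taken from Tao \cite{Tao}: first prescribe the quadratic quantities $|u|^2$ and $\partial u\cdot\partial u$, then find $u$ by isometric embedding, and finally define $F$. His solution is discretely self-similar, so it lives on a compact quotient, and his potential is not required to be near $F_*$. We need three further ingredients.
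\begin{itemize}
\item An exact solution of the conservation laws in which all the energy collects in a thin shell behind the light cone.
\item A realization of this solution by Nash spirals \cite{N1} whose wave vectors obey the dispersion relation of the equation. This makes the correction to the potential small.
\item A quantitative embedding of the non-compact space-time. We replace the circle in Nash's spiral by a Diophantine line on a torus. Distinct sheets of the solution then stay much farther apart than the size of the correction.
\end{itemize}

\section{Notations}

A \emph{potential of class $C^K$}, $K\geq2$, is a function $F:\R^m\to[0,\infty)$ which is positive and $C^K$ away from $0$ and satisfies $F(\lambda Z)=\lambda^{p+1}F(Z)$ for $\lambda>0$. We write $\|\cdot\|_K$ for the $C^K$ norm on $\{1/2\leq|Z|\leq2\}$. We identify $\C^n$ with $\R^{2n}$, and the dot is the real inner product. We put $\Box=\partial_t^2-\Delta$ and
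\[
r=|x|,\qquad y=r^2,\qquad \tau=t-r,\qquad s=t+r,\qquad T=(t^2+r^2)^{1/2}.
\]
Throughout, $p\neq p_e$ and
\[
\nu=1-\frac{d(p-1)}{2(p+1)},\qquad N=T^\nu,\qquad \Omega(N_0)=\{t\geq0,\ T>0,\ N\geq N_0\}.
\]
A solution with unit energy spread over the scale $T$ oscillates about $N$ times on that scale. If $p<p_e$, then $\nu>0$ and $N\to\infty$ means $T\to\infty$. If $p>p_e$, then $\nu<0$ and $N\to\infty$ means $T\to0$. The two cases are treated together.

\paragraph{Constants} Given $d,p,K$, we choose a small $\delta>0$ and set
\[
\kappa=\delta\nu,\qquad\beta=1-2\kappa,\qquad |\kappa|<1/10 .
\]
Thus $T^\kappa=N^\delta$ is large in both cases. The threshold $N_0$ is chosen last. Implicit constants in $\lesssim$ and $\simeq$ do not depend on $N_0$ or on the point. We write $A\lessapprox B$ if $A\lesssim N^{C\delta}B$, where $C$ depends only on $d,p,K$ and the number of derivatives involved. Only finitely many derivatives are used, so each loss $N^{C\delta}$ is an arbitrarily small power of $N$ when $\delta$ is small.

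\paragraph{Symbols} We write $f\in S^a$ if $f$ is a smooth function of $(t,y)$, up to $y=0$, and $|\partial_t^k\partial_y^lf|\lessapprox T^{a-k-2l}$ for all $k,l$.

\section{Main results}

\begin{theorem}[Failure of scattering]\label{thm1}
Let $d\geq3$, $1<p<p_e$, $K\geq2$ and $m=2048K+76$. There exists $\beta\in(0,1)$ with the following property. For every $\eps>0$ there are a potential $F$ of class $C^K$ on $\R^m$ with $\|F-F_*\|_K<\eps$, a time $t_0>0$, and a radial solution $u\in C^{K+2}(\R^d\times[t_0,\infty))$ of \eqref{nlw} with energy $0<E<\infty$, such that:
\begin{itemize}
\item[(i)] All the energy is retarded:
\[
\lim_{t\to+\infty}\int_{t^\beta\leq t-|x|\leq4t^\beta}\frac12|\nabla_{x,t}u|^2\,\dd x=E.
\]
\item[(ii)] The solution does not scatter. Indeed, for every finite-energy free wave $v$,
\[
\lim_{t\to+\infty}\|\nabla_{x,t}(u-v)\|_{L^2}^2=2E+\|\nabla_{x,t}v\|_{L^2}^2 .
\]
\item[(iii)] The data at time $t_0$ have finite energy with weight $(1+|x|)^{\kappa'}$ for all $\kappa'<(1-\beta)/2$.
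\end{itemize}
\end{theorem}

\begin{remark}
For small $\eps$ the potential $F$ is strictly convex. By rescaling, the energy of the non-scattering solution can be made arbitrarily small.
\end{remark}

\begin{remark}
The theorem does not decide the problem for $F=F_*$, and the proof needs many components. It shows that a proof of finite-energy scattering, even for radial data, cannot remain valid for systems under small $C^K$ perturbations of the potential, for any $K$. This excludes arguments which use the nonlinearity only through positivity, homogeneity, convexity and bounds on finitely many derivatives. The sub-critical argument of \cite{LLS} is of this kind, so the Coulomb term is essential to it.
\end{remark}

On the other side of the critical power the construction gives the following.

\begin{theorem}[Blow-up with concentration of energy]\label{thm2}
Let $d\geq3$, $p>p_e$, $K\geq2$, $m=2048K+76$ and $\eps>0$. There are a potential $F$ of class $C^K$ on $\R^m$ with $\|F-F_*\|_K<\eps$, a time $t_0>0$, and compactly supported radial data in $C^{K+2}\times C^{K+1}$, such that \eqref{nlw} has a $C^{K+2}$ solution with these data in the cone $\{|x|\leq t_0-t,\ 0\leq t<t_0\}$ and
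\[
\lim_{t\to t_0}\int_{|x|\leq t_0-t}\Big(\frac12|\nabla_{x,t}u|^2+F(u)\Big)\dd x>0 .
\]
In particular these data have no $C^2$ solution on $\R^d\times[0,t_0]$.
\end{theorem}

\begin{remark}
For a discretely self-similar solution, such as the one in \cite{Tao}, the energy in the backward cone tends to zero. Together, the two theorems show that $p_e$ is the only power for which global regularity and scattering can hold for all potentials near $F_*$.
\end{remark}

\section{The structure of this work}
\begin{itemize}
\item Chapter 2 constructs the energy distribution.
\item Chapter 3 realizes it by a field $u$ which nearly solves an explicit equation.
\item Chapter 4 absorbs the remaining error into the potential.
\item Chapter 5 deduces the main theorems.
\item Chapter 6 is an appendix with two classical lemmas.
\end{itemize}

\chapter{A prescribed energy distribution}

For a radial $C^2$ field $u$, put
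\begin{equation}\label{gram}
M=|u|^2,\qquad e_0=|u_t|^2,\qquad e_1=|u_r|^2,\qquad j=-u_t\cdot u_r .
\end{equation}
Let $\Phi$ be a radial function, which will be $F(u)$. By the product rule, for $r>0$ the three identities
\begin{equation}\label{three}
\Box u\cdot u_t=-\Phi_t,\qquad \Box u\cdot u_r=-\Phi_r,\qquad \Box u\cdot u=-(p+1)\Phi
\end{equation}
are respectively equivalent to
\begin{align}
\partial_t\Big(\frac{e_0+e_1}2+\Phi\Big)+r^{1-d}\partial_r(r^{d-1}j)&=0,\label{c1}\\
\partial_tj+\partial_r\Big(\frac{e_0+e_1}2-\Phi\Big)+\frac{d-1}re_1&=0,\label{c2}\\
e_0-e_1&=(p+1)\Phi+\tfrac12\Box M.\label{c3}
\end{align}
In this chapter we solve \eqref{c1}--\eqref{c3} without reference to $u$. We write
\[
e=\frac{e_0+e_1}2+\Phi,\qquad
\mathbf E=\begin{pmatrix}e_0&-Tj/r\\-Tj/r&T^2e_1/r^2\end{pmatrix},\qquad \xi=\frac{\tau}{s^\beta}.
\]
Fix $\psi\in C_c^\infty((1,2))$ with $\psi\geq0$ and $\int\psi(\xi)\,\dd\xi/\xi=\beta/2$.

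\begin{proposition}\label{flow}
If $\delta$ is small and $N_1$ is large, then \eqref{c1}--\eqref{c3} have a solution on $\Omega(N_1)$ with the following properties.
\begin{itemize}
\item[(i)] $M\in S^{-2d/(p+1)}$, while $\Phi$ and the entries of $\mathbf E$ belong to $S^{-d}$. Moreover
\[
M\gtrapprox T^{-2d/(p+1)},\qquad \mathbf E\gtrapprox T^{-d}\,{\rm Id},\qquad e_0-e_1-M^{(p+1)/2}\in N^{-2}S^{-d}.
\]
\item[(ii)] There is a function $a(\tau)$, tending to $1$ as $\tau^\nu\to\infty$, such that
\[
\Big|r^{d-1}e-\frac{a(\tau)\psi(\xi)}{2\beta\tau}\Big|+r^{d-1}|\Phi|\lesssim s^{-1-\kappa}+\mathbf 1_{\xi\geq1}\,\tau^{-1-\kappa}.
\]
\end{itemize}
\end{proposition}

\section{The idea}

We first drop the term $\frac12\Box M$ from \eqref{c3}; it is restored in Section \ref{sec:restore}. Put
\[
G=r^{d-1}\Phi,\qquad P=r^{d-1}(e_0+e_1+2j),\qquad Q=r^{d-1}(e_0+e_1-2j).
\]
The functions $P$ and $Q$ measure the outgoing and the incoming energy. Let $c=(d-1)(p-1)/2$. In the coordinates $(\tau,s)$, the sum and the difference of \eqref{c1} and \eqref{c2} read
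\begin{equation}\label{null}
\partial_sP=\mathcal P[G]:=\frac{cG}r-2\partial_\tau G,\qquad
-\partial_\tau Q=\mathcal Q[G]:=\frac{cG}r+2\partial_sG .
\end{equation}
We also have
\begin{equation}\label{det}
r^{d-1}e=\frac{P+Q}4+G,\qquad PQ-(p+1)^2G^2=4r^{2d-2}(e_0e_1-j^2).
\end{equation}

Our solution has two parts. A weak incoming stream is turned around near the origin. The resulting outgoing stream is then absorbed by a thin shell at $\tau\simeq s^\beta$, so that no energy reaches null infinity. The picture resembles the relativistic blast waves of Blandford and McKee \cite{BM}.

\section{The ambient flow}

\begin{lemma}\label{ambient}
There are functions $G_a,Q_a$ on $\{t\geq0,\ r>0\}$, $P_{\rm in}$ on $\{0<r<t\}$ and $P_{\rm out}$ on $\{t\geq0,\ r\geq t/3,\ r>0\}$, smooth and homogeneous of degree $-1-\kappa$, such that $(P_{\rm in},Q_a,G_a)$ and $(P_{\rm out},Q_a,G_a)$ solve \eqref{null} and:
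\begin{itemize}
\item[(a)] For $r\geq t/3$, the functions $G_a,Q_a,P_{\rm out}$ are positive and $P_{\rm out}Q_a\geq4(p+1)^2G_a^2$.
\item[(b)] For $t/3\leq r<t$, we have $P_{\rm in}-P_{\rm out}=p_*\tau^{-1-\kappa}$ with a constant $p_*>0$.
\item[(c)] For $0\leq r\leq t/3$, the fields $\Phi$ and $\mathbf E$ given by $(P_{\rm in},Q_a,G_a)$ are smooth in $(t,y)$, $\Phi$ is positive, and $\mathbf E$ is positive definite.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: near the axis.} Choose $\varphi\in C^\infty([0,\infty))$ with $\varphi'<0$ on $[0,1)$ and $\varphi=0$ on $[1,\infty)$. For $0<h<1/6$ let $\zeta=r/(ht)$ and set
\[
\Phi=t^{-d-\kappa}\varphi(\zeta^2),\qquad e_1=t^{-d-\kappa}\zeta^{1-d}I(\zeta),\qquad j=t^{-d-\kappa}\zeta^{1-d}J(\zeta),
\]
with $e_0=e_1+(p+1)\Phi$. Equations \eqref{c1} and \eqref{c2} become
\begin{align*}
J'&=h(1+\kappa+\zeta\partial_\zeta)\Big(I+\frac{p+3}2\zeta^{d-1}\varphi(\zeta^2)\Big),\\
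I'&=h(1+\kappa+\zeta\partial_\zeta)J-(p-1)\zeta^d\varphi'(\zeta^2).
\end{align*}
This linear system is regular on $|\zeta|\leq2$, and we solve it with $I(0)=J(0)=0$. The source is $O(\zeta^{d-1})$, so $I,J=O(\zeta^d)$. By uniqueness, $J$ has the parity of $\zeta^d$ and $I$ that of $\zeta^{d+1}$. Hence $I=\zeta^{d+1}\tilde I$ and $J=\zeta^d\tilde J$, where $\tilde I,\tilde J$ are smooth functions of $\zeta^2$ which depend continuously on $h$. At $h=0$,
\[
\tilde J=0,\qquad \tilde I=-(p-1)\int_0^1\lambda^d\varphi'(\lambda^2\zeta^2)\,\dd\lambda>0 .
\]
We can therefore fix $h>0$ so small that
\[
\tilde I>0,\qquad \tilde J^2<\tilde I\big(\zeta^2\tilde I+(p+1)\varphi(\zeta^2)\big)\qquad\text{for }0\leq\zeta\leq1 .
\]
This says that $\mathbf E$ is positive definite for $0\leq r\leq ht$.

Denote this solution of \eqref{null} by $(P_0,Q_0,G_0)$. For $\zeta\geq1$ we have $G_0=0$. By \eqref{null} and homogeneity, $P_0=p_0\tau^{-1-\kappa}$ and $Q_0=q_0s^{-1-\kappa}$ there, and $p_0,q_0>0$ because $|J(1)|<I(1)$. These formulas extend $P_0$ to $\tau>0$ and $Q_0$ to $s>0$.

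\emph{Step 2: making $G$ positive.} Let $G_1=\eta s^{-1-\kappa}\varphi_1(\tau/s)$, where $\eta>0$ is small and $\varphi_1$ is smooth. We require $\varphi_1$ to vanish for $r\leq ht/2$, to be positive for $r>ht/2$, and to equal $e^{(2c+1)\tau/s}$ for $r\geq t/3$. Set $G_a=G_0+G_1$ and
\[
Q_a=Q_0+\int_\tau^s\mathcal Q[G_1](\tau',s)\,\dd\tau',\qquad
P_{\rm in}=P_0+\int_\tau^s\mathcal P[G_1](\tau,s')\,\dd s',
\]
\[
P_{\rm out}=-\int_s^\infty\mathcal P[G_1](\tau,s')\,\dd s' .
\]
These functions are smooth and homogeneous, and they solve \eqref{null}. The first two integrals vanish for $r\leq ht/2$ and are $O(\eta)$ on compact sets of directions. This gives (c) for small $\eta$.

In the region $r\geq t/3$ we have $r\geq s/4$, so $-\mathcal P[G_1]\geq2G_1/s$. The region is preserved when $s$ increases with $\tau$ fixed. Thus, with constants independent of $\eta$,
\[
P_{\rm out}\simeq G_a\simeq\eta s^{-1-\kappa},\qquad Q_a=(q_0+O(\eta))s^{-1-\kappa}.
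\]
This gives (a). Finally, $P_{\rm in}-P_{\rm out}$ is homogeneous and independent of $s$. So it equals $p_*\tau^{-1-\kappa}$ with $p_*=p_0+O(\eta)>0$.
\end{proof}

\section{The retarded shell}

We now join $P_{\rm in}$ to $P_{\rm out}$ across the shell $1\leq\xi\leq2$. In the shell,
\begin{equation}\label{scales}
\tau/s\simeq N^{-2\delta},\qquad 1/r\simeq1/s\simeq\tau^{-1-2\kappa/\beta}=o(\tau^{-1-\kappa})\quad\text{as }N\to\infty .
\end{equation}
For $\tau^\nu$ large define
\[
b(\tau)=c\int\psi(\xi)\frac{\dd s}{sr}=\frac{2c}\beta\int\frac{\psi(\xi)}{(\tau/\xi)^{1/\beta}-\tau}\frac{\dd\xi}\xi\simeq\tau^{-1-2\kappa/\beta}.
\]
Both $b$ and $\tau^{-1-\kappa}$ are integrable at the end $\tau^\nu\to\infty$. Hence
\begin{equation}\label{ode}
a'-ba=p_*\tau^{-1-\kappa}
\end{equation}
has a solution which tends to $1$ at that end. It satisfies $a'\simeq\tau^{-1-\kappa}$ and $|a^{(k)}|\lesssim\tau^{-k-\kappa}$ for $k\geq1$. Put
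\[
G_2=\frac{a(\tau)\psi(\xi)}s,\qquad P_2=-\int_s^\infty\mathcal P[G_2](\tau,s')\,\dd s',\qquad Q_2=\int_\tau^s\mathcal Q[G_2](\tau',s)\,\dd\tau' .
\]
This triple solves \eqref{null}. Since $\partial_\tau\psi(\xi)=-\frac s{\beta\tau}\partial_s\psi(\xi)$, we have
\[
P_2=\frac{2a\psi(\xi)}{\beta\tau}+\int_s^\infty\Big(2a'-\frac{ca}{r'}\Big)\psi(\xi')\frac{\dd s'}{s'},
\]
where $r',\xi'$ are the values of $r,\xi$ at $(\tau,s')$.

Thus $P_2=0$ for $\xi\leq1$. For $\xi\geq2$ the integral covers the whole shell and $\int\psi(\xi')\,\dd s'/s'=1/2$, so $P_2=p_*\tau^{-1-\kappa}$ by \eqref{ode}. By \eqref{scales} the integrand is nonnegative. Therefore
\begin{equation}\label{P2}
0\leq P_2-\frac{2a\psi(\xi)}{\beta\tau}\lesssim\mathbf 1_{\xi\geq1}\tau^{-1-\kappa}.
\end{equation}
The function $\mathcal Q[G_2]$ is $O(s^{-2})$ and is supported in a $\tau$-interval of length $s^\beta$. So $|Q_2|\lesssim s^{-1-2\kappa}$, and $Q_2=0$ for $\xi\geq2$.

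On $\Omega(N_1)$ define
\[
G=G_a+G_2,\qquad Q=Q_a+Q_2,\qquad
P=\begin{cases}P_{\rm out}+P_2,&r\geq t/3,\\ P_{\rm in},&\xi\geq2 .\end{cases}
\]
The two regions cover $\Omega(N_1)$, and the two definitions agree by Lemma \ref{ambient}(b). For $r\leq t/3$ this is the ambient flow.

We check positivity for $r\geq t/3$. There $Q\geq\frac34Q_a\simeq s^{-1-\kappa}$, and $1/\tau\simeq s^{-1+2\kappa}$ in the shell. By \eqref{P2} and Lemma \ref{ambient}(a), for some constants $c_1,C_1>0$,
\[
PQ\geq\tfrac34P_{\rm out}Q_a+c_1\psi s^{-2+\kappa},\qquad
(p+1)^2G^2\leq\tfrac12P_{\rm out}Q_a+C_1\psi s^{-2}.
\]
Since $s^\kappa$ is large, $PQ-(p+1)^2G^2\gtrsim s^{-2-2\kappa}$. Together with \eqref{det} and Lemma \ref{ambient}(c), this gives, on all of $\Omega(N_1)$,
\[
\Phi\gtrsim T^{-d-\kappa},\qquad e_0>0,\qquad \det\mathbf E\gtrsim T^{-2d-2\kappa}.
\]

The ambient terms are smooth and homogeneous. Using $\xi'$ as the variable of integration in $P_2$ and $Q_2$, we see that each derivative of a shell term costs at most $s^{-\beta}\simeq N^{2\delta}/T$. Hence $\Phi$ and the entries of $\mathbf E$ lie in $S^{-d}$, and so $\mathbf E\gtrapprox T^{-d}{\rm Id}$. Estimate (ii) of Proposition \ref{flow} follows from \eqref{det}, \eqref{scales} and \eqref{P2}.

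\section{Proof of Proposition \ref{flow}}\label{sec:restore}

Let $M=((p+1)\Phi)^{2/(p+1)}$, with $\Phi$ as just constructed. Then $M$ has the bounds stated in (i). Since $2+\frac{2d}{p+1}=d+2\nu$, we have $f:=\Box M\in N^{-2}S^{-d}$. It remains to add a small solution $(e_0',e_1',j',\Phi')$ of the linear system \eqref{c1}--\eqref{c3}, with $M$ held fixed.

Let $D=r\partial_r$ and $k=(d-1)(p+3)/4$. Given functions $v$ and $\Phi'$, set
\begin{gather*}
j'=-rv_t,\qquad e_1'=(D+d)v-\frac{p+3}2\Phi'-\frac f4,\\
e_0'=e_1'+(p+1)\Phi'+\frac f2 .
\end{gather*}
Then \eqref{c1} and \eqref{c3} hold, and \eqref{c2} becomes
\begin{equation}\label{corr}
2(D+k)\Phi'=(D+d-1)(D+d)v-r^2v_{tt}-\frac{d-1}4f .
\end{equation}
Note that $k>d-1$. There are two cases.
\begin{itemize}
\item Suppose $k\neq d$. Divide polynomials:
\[
(D+d-1)(D+d)(D+k+2)=\pi_0+(D+k)\pi_1(D),
\]
where $\pi_0=2(k-d+1)(k-d)\neq0$. Since $r^2(D+k+2)=(D+k)r^2$, equation \eqref{corr} is solved by
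\[
v=\alpha(D+k+2)f,\qquad 2\Phi'=\alpha\big(\pi_1(D)f-r^2f_{tt}\big),\qquad\alpha=\frac{d-1}{4\pi_0}.
\]
\item Suppose $k=d$, which is the conformal power. Since $(D+d)(M_r/r)=\Delta M$, equation \eqref{corr} is solved by
\[
v=\alpha M_r/r,\qquad 2\Phi'=(d-1)v-\alpha f,\qquad\alpha=\frac{d-1}{4d}.
\]
\end{itemize}
In both cases $v,\Phi'\in N^{-2}S^{-d}$. By \eqref{c2},
\[
(d-1)e_1'/r^2=v_{tt}-2\partial_y\big((D+d)v-2\Phi'\big).
\]
So the entries of the corresponding matrix $\mathbf E'$ also lie in $N^{-2}S^{-d}$. For small $\delta$ and large $N_1$, adding this correction preserves the lower bounds and estimate (ii). For the corrected fields,
\[
e_0-e_1-M^{(p+1)/2}=(p+1)\Phi'+f/2\in N^{-2}S^{-d}.
\]
This completes the proof. \qed

\chapter{Construction of the field}

In this chapter we find a field $u$ which satisfies \eqref{gram} exactly and solves a nearly pure power equation approximately.

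Let $n=64K+2$. Lemma \ref{helix} gives frequencies $\omega_1,\dots,\omega_n$, as close to $1$ as we wish, with $\sum\omega_k^2=n$. They define a curve
\[
\mathbf h(\theta)=n^{-1/2}(e^{i\omega_1\theta},\dots,e^{i\omega_n\theta})\in\C^n .
\]
With $\Lambda={\rm diag}(\omega_k^2)$ we have
\begin{equation}\label{hprop}
|\mathbf h|=|\mathbf h'|=\Lambda\mathbf h\cdot\mathbf h=1,\qquad\mathbf h\cdot\mathbf h'=0,\qquad\mathbf h''=-\Lambda\mathbf h .
\end{equation}
The target is $(\C^n)^8\times(\C^n)^8\times\C^6=\R^m$, where $m=32n+12=2048K+76$. Let $\Lambda$ act on each copy of $\C^n$, and as the identity on $\C^6$. Define
\[
F_0(Z)=\frac{(\Lambda Z\cdot Z)^{(p+1)/2}}{p+1}.
\]
We fix the $\omega_k$ so that $\|F_0-F_*\|_K<\eps/2$.

\section{Coordinates at the scale of the wavelength}

Put
\[
X=(X_1,X_2)=N\Big(\frac tT,\frac y{T^2}\Big),\qquad A=T^{-d/(p+1)} .
\]
The map $(t,y)\mapsto X$ is a diffeomorphism of the punctured closed quadrant. Its inverse is given by
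\[
N=\tfrac12\Big(X_2+\sqrt{X_2^2+4X_1^2}\Big),\qquad T=N^{1/\nu},\qquad t=\frac{TX_1}N,\qquad y=\frac{T^2X_2}N .
\]
From now on $\Omega(N_0)$ is viewed as a subset of the $X$-plane, and $\partial$ denotes a derivative in $X$. By homogeneity, $|X|\simeq N$, and $f\in S^0$ means $|\partial^kf|\lessapprox N^{-k}$ for all $k$.

We have $\Box=\partial_t^2-4y\partial_y^2-2d\partial_y$ and $A^{p-1}=N^2/T^2$. Therefore
\[
\Box(Az)=A^p\mathcal Lz,\qquad\mathcal L=g^{ab}\partial_a\partial_b+g^a\partial_a+g^0,
\]
where $g^{ab},g^a,g^0$ are smooth and homogeneous in $X$ of degrees $0,-1,-2$.

Define a function $\mu=M/A^2$ and a quadratic form
\[
\gamma=A^{-2}\big(e_0\,\dd t^2-2j\,\dd t\,\dd r+e_1\,\dd r^2-A\,\dd A\,\dd\mu-\mu\,\dd A^2\big).
\]
Then $u=Az$ satisfies \eqref{gram} as soon as
\begin{equation}\label{gramz}
|z|^2=\mu,\qquad\dd z\cdot\dd z=\gamma .
\end{equation}
The last two terms of $\gamma$ have $X$-components in $N^{-2}S^0$. Since $A^{p+1}=T^{-d}$, Proposition \ref{flow}(i) gives
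\begin{equation}\label{mugamma}
\mu,\gamma_{ab}\in S^0,\qquad\mu\gtrapprox1,\qquad\gamma\gtrapprox{\rm Id},\qquad g^{ab}\gamma_{ab}-\mu^{(p+1)/2}\in N^{-2}S^0 .
\end{equation}

\begin{proposition}\label{field}
If $\delta$ is small and $N_0$ is large, there is $z\in C^{K+2}(\Omega(N_0);\R^m)$ satisfying \eqref{gramz} and such that, with $R=\mathcal Lz+\nabla F_0(z)$,
\[
|\partial^kz|\lessapprox1\quad(k\leq K+2),\qquad|\partial^kR|\lessapprox N^{-1/8}\quad(k\leq K).
\]
\end{proposition}

\section{Spirals on the mass shell}

We work on $\Omega(N_0/2)$. Let $\gamma_0$ be the constant metric of Lemma \ref{gunther}, and put
\[
\varrho=N^{-1/8},\qquad\sigma=1/\log N,\qquad\mu_1=\mu-\varrho^2,\qquad\gamma_1=\gamma-\varrho^2\gamma_0 .
\]
Then $\mu_1\gtrapprox1$ and $\gamma_1\gtrapprox{\rm Id}$.

\paragraph{Cells} Choose $\chi\in C_c^\infty((-1,1)^2)$ with $\chi\geq0$ and $\sum_{\alpha\in\Z^2}\chi(\cdot-\alpha)^2=1$. Set $\chi_\alpha(X)=\chi(N^{-1/2}X-\alpha)$ and call its support the cell $\alpha$. On this cell, $|\alpha|\simeq N^{1/2}$ and $|\partial^k\chi_\alpha|\lesssim N^{-k/2}$. The cell has diameter $O(N^{1/2})$. Distinct cells whose indices are congruent modulo $2$ are disjoint. In each cell that meets $\Omega(N_0/2)$, fix a point $X_\alpha\in\Omega(N_0/2)$.

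\paragraph{Wave vectors} By positivity there are covectors $\mathbf k_{\alpha,1},\mathbf k_{\alpha,2}$ with
\begin{equation}\label{decomp}
\frac{\gamma_1}{\mu_1}(X_\alpha)=\frac12\big(\mathbf k_{\alpha,1}\otimes\mathbf k_{\alpha,1}+\mathbf k_{\alpha,2}\otimes\mathbf k_{\alpha,2}\big).
\end{equation}
This identity is preserved when a rotation matrix is applied to the pair. Rotation by $\pi/2$ reverses the sign of $g(\mathbf k_{\alpha,1},\mathbf k_{\alpha,1})-g(\mathbf k_{\alpha,2},\mathbf k_{\alpha,2})$. So we can arrange that this difference vanishes at $X_\alpha$. Both terms then equal $g^{ab}\gamma_{1,ab}/\mu_1$ at that point. By \eqref{mugamma}, on the cell we have $|\mathbf k_{\alpha,i}|\lessapprox1$ and
\begin{equation}\label{shell}
\big|\partial^k\big(g(\mathbf k_{\alpha,i},\mathbf k_{\alpha,i})-\mu^{(p-1)/2}\big)\big|\lessapprox N^{-1/4},\qquad k\geq0 .
\end{equation}
This is the dispersion relation of the equation, up to a small error.

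\paragraph{Phases} Enumerate $\Z^2$ by nondecreasing $|\alpha|$, and let $l_\alpha\simeq|\alpha|^2$ be the position of $\alpha$ in the list. Put
\[
\theta_{\alpha,i}(X)=l_\alpha^2+\mathbf k_{\alpha,i}\cdot(X-X_\alpha).
\]
On the cell, $l_\alpha\simeq N$ and $|\theta_{\alpha,i}-l_\alpha^2|\lessapprox N^{1/2}$. Also $|l_\alpha^2-l_{\alpha'}^2|\geq l_\alpha+l_{\alpha'}$ for $\alpha\neq\alpha'$. Hence, for $X$ in the cell $\alpha$ and $X'$ in a different cell $\alpha'$,
\begin{equation}\label{phases}
|\theta_{\alpha,i}(X)|\lesssim N(X)^2,\qquad|\theta_{\alpha,i}(X)-\theta_{\alpha',i}(X')|\geq1 .
\end{equation}

Define $z_0$ with values in $(\C^n)^8$. Its eight entries are indexed by $q\in(\Z/2\Z)^2$ and $i\in\{1,2\}$:
\[
(z_0)_{q,i}=\Big(\frac{\mu_1}2\Big)^{1/2}\sum_{\alpha\equiv q}\chi_\alpha\,\mathbf h(\theta_{\alpha,i}).
\]
At each point at most one term of each sum is nonzero. By \eqref{hprop} and \eqref{decomp}, $|z_0|^2=\Lambda z_0\cdot z_0=\mu_1$ and
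\[
\dd z_0\cdot\dd z_0=\sum_\alpha\big(\dd(\mu_1^{1/2}\chi_\alpha)\big)^2+\mu_1\sum_\alpha\chi_\alpha^2\,\frac{\gamma_1}{\mu_1}(X_\alpha).
\]
Consequently
\begin{equation}\label{metricerr}
|\partial^k(\gamma_1-\dd z_0\cdot\dd z_0)|\lessapprox N^{-1/2},\qquad k\geq0 .
\end{equation}

\section{Proof of Proposition \ref{field}}

For $w\in\R^6$ let $\mathbf c(w)=6^{-1/2}(e^{i\sqrt6w_1},\dots,e^{i\sqrt6w_6})$. This is a local isometry into the unit sphere of $\C^6$. We set
\begin{equation}\label{zdef}
z=\big(\sqrt{1-\sigma^2}\,z_0,\ \sigma z_0,\ \varrho\,\mathbf c(w)\big),
\end{equation}
with a map $w(X)$ to be chosen. The second block records the size of $N$ and will be used in the next chapter.

For any $w$ we have $|z|^2=\Lambda z\cdot z=\mu$. The equation $\dd z\cdot\dd z=\gamma$ is equivalent to $\dd w\cdot\dd w=\gamma_0+H$, where
\[
H=\varrho^{-2}\Big(\gamma_1-\dd z_0\cdot\dd z_0-\frac{\mu_1(\dd\sigma)^2}{1-\sigma^2}-(\dd\varrho)^2\Big).
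\]
By \eqref{metricerr}, $|\partial^kH|\lessapprox N^{-1/4}$. Multiply $H$ by a smooth function of $N/N_0$ which is $1$ for $N\geq N_0$ and vanishes near $N\leq N_0/2$. Then extend it to $\R^2$ by higher order reflection across the two axes. The $C^{K+3}(\R^2)$ norm of the extension tends to zero as $N_0\to\infty$. Lemma \ref{gunther} provides $w$, bounded in $C^{K+2}(\R^2)$ uniformly in $N_0$. This proves \eqref{gramz} and the bounds on $z$.

Since $\Lambda z\cdot z=\mu$, we have $R=\mathcal Lz+\mu^{(p-1)/2}\Lambda z$. The third block of $R$ and its first $K$ derivatives are $\lessapprox\varrho=N^{-1/8}$. On a cell, each entry of the first two blocks of $z$ has the form $B\,\mathbf h(\theta_{\alpha,i})$, where $|B|\lessapprox1$ and $|\partial^kB|\lessapprox N^{-1/2}$ for $k\geq1$. The corresponding entry of $R$ is
\[
B\big(\mu^{(p-1)/2}-g(\mathbf k_{\alpha,i},\mathbf k_{\alpha,i})\big)\Lambda\mathbf h(\theta_{\alpha,i})
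\]
plus terms which, with their derivatives, are $\lessapprox N^{-1/2}$. Estimate \eqref{shell} finishes the proof. \qed

\chapter{Construction of the potential}

In this chapter we perturb $F_0$ so that $u=Az$ becomes an exact solution.

\begin{proposition}\label{potential}
If $\delta$ is small and $N_0$ is large, there is a potential $F$ of class $C^K$ with $\|F-F_*\|_K<\eps$ such that $\Box u+\nabla F(u)=0$ and $F(u)=\Phi$ on $\Omega(2N_0)$.
\end{proposition}

We write
\[
\hat z=\frac z{|z|}=\frac u{|u|},\qquad\ell=N^{-1/(16K)} .
\]

\section{Separation of the sheets}

\begin{lemma}\label{separation}
Let $X_0\in\Omega(N_0)$ and $\ell_0=\ell(X_0)$.
\begin{itemize}
\item[(a)] If $X\in\Omega(N_0)$ and $|\hat z(X)-\hat z(X_0)|\leq4\ell_0$, then $|X-X_0|\leq1$.
\item[(b)] There is a smooth map $\Xi$ from the ball $B(\hat z(X_0),2\ell_0)\subset\R^m$ to the unit disc about $X_0$ such that $\Xi(\hat z(X))=X$ whenever $X\in\Omega(N_0)$ and $\hat z(X)$ lies in this ball. Its derivatives of orders $1,\dots,K$ are $\lessapprox1$, with $N=N(X_0)$.
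\end{itemize}
\end{lemma}

\begin{proof}
The first block of $\hat z$ has norm at least $1/2$, and the ratio of the norm of the second block to that of the first is $\sigma/\sqrt{1-\sigma^2}$. The hypothesis of (a) therefore gives $|\sigma(X)-\sigma(X_0)|\lesssim\ell_0$. As $\sigma=1/\log N$ and $\ell_0\log^2N(X_0)$ is small, it follows that $N(X)\simeq N(X_0)=:N$.

At most four cells contain $X_0$, so $\chi_\alpha(X_0)\geq1/2$ for some $\alpha$. Let $q$ be the class of $\alpha$. The entries $(q,i)$ of the first blocks of $\hat z(X_0)$ and $\hat z(X)$ are
\[
B_0\,\mathbf h(\theta_{\alpha,i}(X_0))\qquad\text{and}\qquad B\,\mathbf h(\theta_{\alpha',i}(X)),
\]
where $B_0\geq1/4$, $B\geq0$ and $\alpha'\equiv q$. Comparing norms gives $|B-B_0|\leq4\ell_0$. So $X$ lies in the cell $\alpha'$, and
\[
|\mathbf h(\theta_{\alpha,i}(X_0))-\mathbf h(\theta_{\alpha',i}(X))|\lesssim\ell_0,\qquad i=1,2 .
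\]
Both phases are $O(N^2)$ by \eqref{phases}. Our choice of $n$ gives $\frac4{n-1}<\frac1{16K}$, so $\ell_0=o(N^{-4/(n-1)})$. Lemma \ref{helix} now yields
\begin{equation}\label{close}
|\theta_{\alpha,i}(X_0)-\theta_{\alpha',i}(X)|\lesssim\ell_0 .
\end{equation}
By \eqref{phases}, $\alpha'=\alpha$. Hence $|\mathbf k_{\alpha,i}\cdot(X-X_0)|\lesssim\ell_0$ for $i=1,2$. By \eqref{decomp} and $\gamma_1/\mu_1\gtrapprox{\rm Id}$, we get $|X-X_0|\lessapprox\ell_0$. This proves (a).

For $Z\in\R^m$ let $Z^{(i)}\in\C$ be the first coordinate of the entry $(q,i)$ of the first block. Then $|\hat z^{(i)}(X_0)|\geq1/(4\sqrt n)$. Define $\Xi(Z)$ by the two linear equations
\[
\mathbf k_{\alpha,i}\cdot(\Xi(Z)-X_0)=\omega_1^{-1}\,{\rm Arg}\big(Z^{(i)}/\hat z^{(i)}(X_0)\big),\qquad i=1,2 .
\]
The derivative bounds and the estimate $|\Xi-X_0|\lessapprox\ell_0$ follow from the lower bound on $\gamma_1/\mu_1$. If $Z=\hat z(X)$, then by \eqref{close} the right hand side equals $\theta_{\alpha,i}(X)-\theta_{\alpha,i}(X_0)$. Thus $\Xi(Z)=X$.
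\end{proof}

\section{Proof of Proposition \ref{potential}}

\paragraph{The prescribed gradient} By Propositions \ref{flow} and \ref{field}, $u$ satisfies \eqref{three}. Put $W=-\Box u-\nabla F_0(u)$ and $\Phi_1=\Phi-F_0(u)$. Then $W\cdot\dd u=\dd\Phi_1$ and $W\cdot u=(p+1)\Phi_1$. These identities extend to $y=0$ by continuity. Normalize by
\[
\hat W=|u|^{-p}W=-|z|^{-p}R,\qquad\hat\Phi=|u|^{-p-1}\Phi_1 .
\]
The two identities become
\begin{equation}\label{compat}
\hat W\cdot\hat z=(p+1)\hat\Phi,\qquad\hat W\cdot\dd\hat z=\dd\hat\Phi .
\end{equation}
By Proposition \ref{field} and the first identity, $\hat W$, $\hat\Phi$ and their first $K$ derivatives are $\lessapprox N^{-1/8}$. The first $K$ derivatives of $\hat z$ are $\lessapprox1$. We extend $\hat z,\hat W,\hat\Phi$ across the axes by higher order reflection, keeping these bounds on the unit disc about every point of $\Omega(2N_0)$.

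\paragraph{A partition of unity in the target} By Vitali's covering lemma there are points $Y_j\in\Omega(2N_0)$ such that the open balls $\mathcal B_j=B(\hat z(Y_j),\ell(Y_j))$ cover $\hat z(\Omega(2N_0))$, while the balls $\frac15\mathcal B_j$ are disjoint. Disjointness implies $N(Y_j)\to\infty$.

If $2\mathcal B_i$ meets $2\mathcal B_j$, apply Lemma \ref{separation}(a) at the centre of the larger ball. It gives $|Y_i-Y_j|\leq1$, so the two radii are comparable. Counting volumes, each $2\mathcal B_j$ meets a bounded number of the others.

Choose cut-offs $\phi_j\in C_c^\infty(2\mathcal B_j)$, equal to $1$ on $\mathcal B_j$, with $|\nabla^k\phi_j|\lesssim\ell(Y_j)^{-k}$. Set $\tilde\phi_j=\phi_j\prod_{i<j}(1-\phi_i)$. These functions obey the same derivative bounds, and $\sum\tilde\phi_j=1$ on $\bigcup\mathcal B_j$.

\paragraph{The extension} Let $\Xi_j$ be the map of Lemma \ref{separation}(b) at $Y_j$. On $2\mathcal B_j$ define
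\[
\Psi_j(Z)=\hat\Phi(\Xi_j(Z))+\hat W(\Xi_j(Z))\cdot\big(Z-\hat z(\Xi_j(Z))\big).
\]
Suppose $Z=\hat z(X)\in2\mathcal B_j$ with $X\in\Omega(2N_0)$. Then $\Xi_j(Z)=X$, so $\Psi_j(Z)=\hat\Phi(X)$. By \eqref{compat},
\[
\dd\Psi_j=\hat W\cdot\dd Z+(\dd\hat\Phi-\hat W\cdot\dd\hat z)\circ\dd\Xi_j=\hat W\cdot\dd Z
\]
at that point. Moreover, with $N=N(Y_j)$,
\[
\|\tilde\phi_j\Psi_j\|_{C^K}\lessapprox\ell^{-K}N^{-1/8}=N^{-1/16},
\]
which is $\lesssim N^{-1/32}$ when $\delta$ is small. By bounded overlap, $\Psi=\sum\tilde\phi_j\Psi_j$ converges in $C^K(\R^m)$ and $\|\Psi\|_{C^K}\lesssim N_0^{-1/32}$. On $\Omega(2N_0)$ it satisfies
\[
\Psi(\hat z)=\hat\Phi,\qquad\nabla\Psi(\hat z)=\hat W .
\]

Finally put
\[
F_1(Z)=|Z|^{p+1}\Psi(Z/|Z|),\qquad F=F_0+F_1 .
\]
For large $N_0$, $F$ is a potential of class $C^K$ with $\|F-F_*\|_K<\eps$. At $\hat z$, the part of $\nabla F_1$ tangent to the sphere is that of $\hat W$. The radial part is $(p+1)\hat\Phi$, which equals $\hat W\cdot\hat z$ by \eqref{compat}. So $\nabla F_1(\hat z)=\hat W$. By homogeneity, $\nabla F_1(u)=W$ and $F_1(u)=\Phi_1$. This proves the proposition. \qed

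\begin{remark}
The estimates on the energy distribution used in Chapters 3 and 4 are only those of Proposition \ref{flow}(i). Any solution of \eqref{c1}--\eqref{c3} which obeys them, with $\delta$ small enough, is therefore realized by an exact solution of a system close to the pure power.
\end{remark}

\chapter{Proof of the main theorems}

Let $F$ and $u$ be given by Proposition \ref{potential}. By \eqref{gram} and $F(u)=\Phi$, the function $e$ of Proposition \ref{flow} is the energy density of $u$. The exponent $\delta$, and hence $\beta$, depends only on $d,p,K$.

For fixed $t$ we have $\dd\xi/\xi=-(1/\tau+\beta/s)\,\dd r$, and $\tau/s\to0$ in the shell. The normalization of $\psi$ therefore gives
\begin{equation}\label{quarter}
\int_0^t\frac{a(\tau)\psi(\xi)}{2\beta\tau}\,\dd r\to\frac14\qquad\text{as }t^\nu\to\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}]
Here $\nu,\kappa>0$ and $\beta<1$. For $t_0=(2N_0)^{1/\nu}$ the half-space $t\geq t_0$ lies in $\Omega(2N_0)$.

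For $r\geq t$, Proposition \ref{flow}(ii) gives $e\lesssim r^{-d-\kappa}$. This proves finiteness of the energy and part (iii), since $\kappa=(1-\beta)/2$. It also gives $r^{d-1}j\to0$ as $r\to\infty$, so the energy is conserved by \eqref{c1}.

The right hand side of Proposition \ref{flow}(ii) has integral $O(t^{-\beta\kappa})$ over $0<r<\infty$. By \eqref{quarter}, $E=|\mathbb S^{d-1}|/4$. In addition, the potential energy and the energy outside the shell $1\leq\xi\leq2$ tend to zero. The shell is contained in $\{t^\beta\leq t-|x|\leq4t^\beta\}$, and (i) follows.

Let $v$ be a finite-energy free wave. By the existence of the radiation field (see \cite{Fr}, and the statement in \cite{Sh2}), the energy of $v$ in $\{|x|\leq t-\lambda(t)\}$ tends to zero whenever $\lambda(t)\to\infty$. Combining this with (i), we obtain $\int\nabla_{x,t}u\cdot\nabla_{x,t}v\,\dd x\to0$. Since $\|\nabla_{x,t}u\|_{L^2}^2\to2E$, part (ii) follows.
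\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Now $\nu,\kappa<0$. With $t_0=\frac12(2N_0)^{1/\nu}$, the solution is defined on $\{t\geq0,\ 0<T\leq2t_0\}$. The right hand side of Proposition \ref{flow}(ii) has integral $O(t^{|\kappa|})$ over $0<r<t$. By \eqref{quarter},
\[
\int_{|x|\leq t}e(x,t)\,\dd x\to|\mathbb S^{d-1}|/4\qquad\text{as }t\to0^+ .
\]
Consider the solution $u(x,t_0-t)$. Multiply its data at $t=0$ by a smooth radial cut-off which equals $1$ for $|x|\leq t_0$ and is supported in $|x|<3t_0/2$. This gives the required data and the required solution in the backward cone.

Since $\nabla F$ is locally Lipschitz, finite speed of propagation shows that any $C^2$ solution with these data agrees with $u(x,t_0-t)$ in the cone. If it were $C^2$ up to time $t_0$, its energy in $\{|x|\leq t_0-t\}$ would tend to zero, which is a contradiction.
\end{proof}

\chapter{Appendix}

We prove here the two classical facts used above. The first is a standard consequence of the Borel-Cantelli lemma.

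\begin{lemma}\label{helix}
Let $n\geq2$. There are vectors $\omega\in\R^n$ with $|\omega|^2=n$, arbitrarily close to $(1,\dots,1)$, for which $\mathbf h(\theta)=n^{-1/2}(e^{i\omega_k\theta})_{k=1}^n$ satisfies
\[
|\mathbf h(\theta)-\mathbf h(\theta')|\gtrsim\min\big\{|\theta-\theta'|,\ |\theta-\theta'|^{-2/(n-1)}\big\}.
\]
The implicit constant depends on $\omega$.
\end{lemma}

\begin{proof}
For an integer $q\geq1$, the set of $(\alpha_2,\dots,\alpha_n)\in[1/2,3/2]^{n-1}$ with
\[
\max_k{\rm dist}(q\alpha_k,\Z)<q^{-2/(n-1)}
\]
has measure $O(q^{-2})$. So almost every point satisfies $\max_k{\rm dist}(q\alpha_k,\Z)\gtrsim q^{-2/(n-1)}$ for all $q\geq1$. Take such a point near $(1,\dots,1)$, and let $\omega$ be the positive multiple of $(1,\alpha_2,\dots,\alpha_n)$ with $|\omega|^2=n$.

We may assume $\theta'=0$. Put $\eta=|\mathbf h(\theta)-\mathbf h(0)|$, and let $q_k$ be an integer nearest to $\omega_k\theta/2\pi$. Then $\omega_k\theta=2\pi q_k+O(\eta)$. If $q_1=0$, then $|\theta|\lesssim\eta$. Otherwise $|q_1|\simeq|\theta|$ and $q_1\alpha_k=q_k+O(\eta)$ for every $k\geq2$, so $\eta\gtrsim|\theta|^{-2/(n-1)}$.
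\end{proof}

The second is a case of Nash's perturbation theorem \cite{N2}. The proof is G\"unther's \cite{Gu}, written on $\R^2$ with uniform norms.

\begin{lemma}\label{gunther}
Let $w_0=(e^{iX_1},e^{iX_2},e^{i(X_1+X_2)}):\R^2\to\R^6$ and $\gamma_0=\dd w_0\cdot\dd w_0$. Let $k\geq3$. If a symmetric tensor $H$ has sufficiently small $C^{k+1}(\R^2)$ norm, then there is $w:\R^2\to\R^6$ with
\[
\dd w\cdot\dd w=\gamma_0+H,\qquad\|w-w_0\|_{C^k(\R^2)}\leq1 .
\]
\end{lemma}

\begin{proof}
We look for $w=w_0+v$ and denote derivatives of $v$ by subscripts. Define
\begin{align*}
B_a(v)&=(\Delta-1)^{-1}(\Delta v\cdot v_a),\\
B_{ab}(v)&=(\Delta-1)^{-1}\Big(2\sum_cv_{ac}\cdot v_{bc}-2\Delta v\cdot v_{ab}-v_a\cdot v_b\Big).
\end{align*}
By the Schauder estimate, these are bounded quadratic maps on $C^{k,1/2}(\R^2)$. Applying $\Delta-1$ to both sides shows that
\[
v_a\cdot v_b=\partial_aB_b+\partial_bB_a+B_{ab}.
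\]
Hence $\dd w\cdot\dd w=\gamma_0+H$ follows from the system
\[
v\cdot\partial_aw_0=-B_a(v),\qquad-2v\cdot\partial_a\partial_bw_0=H_{ab}-B_{ab}(v).
\]
The five vectors $\partial_aw_0$ and $\partial_a\partial_bw_0$, $a\leq b$, are linearly independent and have a constant Gram matrix. Taking $v$ in their span, the system becomes $v=L_1H+L_2B(v)$, where $L_1,L_2$ are smooth periodic matrices. For small $H$, the right hand side is a contraction on a small ball of $C^{k,1/2}(\R^2)$. Its fixed point gives $w$.
\end{proof}

\end{document}
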